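# Maximum likelihood in block models of bounded degree: asymptotic normality and efficiency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymptotic normality of the maximum likelihood estimator (MLE) in stochastic and latent block models is known when degrees grow faster than log n, so that all labels can be recovered. We treat bounded average degree, where they cannot. For any fixed number of classes, and with no signal-to-noise condition, the MLE is √n-consistent whenever the classes have distinct expected degrees. Outside a set of parameters whose Lebesgue measure tends to zero, the model is locally asymptotically normal, the MLE is asymptotically normal and efficient, and the Wilks and Bernstein–von Mises theorems hold. For distinct expected degrees, these conclusions can fail only where the Fisher information jumps. The proof uses neither label recovery nor correlation decay.

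## 1. Results

### 1.1 The model

Fix $k\ge2$. The labels $\sigma_1,\dots,\sigma_n$ are i.i.d. with law $\pi$ on $[k]$. Given the labels, the edge indicators $A_{uv}$, $u<v$, are independent Bernoulli variables with means $B_{\sigma_u\sigma_v}/n$. The matrix $B$ is symmetric, and all $\pi_a$ and $B_{ab}$ are positive and independent of $n$. Only the graph $G_n$ is observed. We use the coordinates
$$\theta=\big(\pi_1,\dots,\pi_{k-1},(\log B_{ab})_{a\le b}\big)\in\Theta\subset\mathbb R^D .$$

Class $a$ has limiting expected degree $d_a=(B\pi)_a$. To remove label switching, fix a compact set $K\subset\Theta$ on which $d_1\le\dots\le d_k$. Let $K^\circ$ be the set of interior points of $K$ with $d_1<\dots<d_k$. Ties form a Lebesgue null set. Put
$$\Lambda_n(\theta)=\log P_\theta(G_n),\qquad S_n=n^{-1/2}\nabla\Lambda_n(\theta),\qquad I_n=I_n(\theta)=\operatorname{Cov}_\theta(S_n),$$
and let $\hat\theta_n$ maximize $\Lambda_n$ over $K$.

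### 1.2 Previous results

Celisse, Daudin and Pierre [4] proved consistency results for dense graphs. Bickel, Choi, Chang and Zhang [2] proved asymptotic normality of the MLE when the average degree divided by $\log n$ tends to infinity. Brault, Keribin and Mariadassou [3] proved it for dense $n\times d$ latent block models with $(\log d)/n\to0$ and $(\log n)/d\to0$. Mariadassou and Tabouy [11] treated sampled networks.

These normality proofs show that the observed likelihood is equivalent to the likelihood with known labels. At bounded degree that equivalence is false (Remark 9).

At bounded degree, Bickel, Chen and Levina [1] obtained √n-consistent moment estimators under nondegeneracy conditions. For two symmetric classes, Mossel, Neeman and Sly [12] showed that consistent estimation is possible above the Kesten–Stigum threshold and impossible below it. Ghandali [7] studies the information carried by cycle counts in the symmetric model. Decelle et al. [6] analysed likelihood inference by the non-rigorous cavity method and predicted discontinuous phase transitions.

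To my knowledge, neither local asymptotic normality nor a limit law for the MLE was known at bounded degree.

### 1.3 New results

Consider the following statements under $P_\theta$. Here $\to$ denotes convergence in probability and $\Rightarrow$ convergence in law.

- **(P1) Local asymptotic normality.** $I_n^{-1/2}S_n\Rightarrow N(0,\mathrm{Id})$, and for every $R$,
$$\sup_{|h|\le R}\big|\Lambda_n(\theta+h/\sqrt n)-\Lambda_n(\theta)-h^TS_n+\tfrac12h^TI_nh\big|\to0 .$$
- **(P2) Normality and efficiency.** $\sqrt n(\hat\theta_n-\theta)-I_n^{-1}S_n\to0$ and $I_n^{1/2}\sqrt n(\hat\theta_n-\theta)\Rightarrow N(0,\mathrm{Id})$.
- **(P3) Observed information and Wilks.** $-n^{-1}\nabla^2\Lambda_n(\hat\theta_n)-I_n\to0$ and $2(\Lambda_n(\hat\theta_n)-\Lambda_n(\theta))\Rightarrow\chi^2_D$.
- **(P4) Bernstein–von Mises.** For a fixed continuous positive prior density on $K$, the total variation distance between the posterior law of $\sqrt n(\theta'-\hat\theta_n)$ and $N(0,I_n^{-1})$ tends to $0$ in probability.

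Together, (P1) and (P2) give efficiency in the sense of Hájek and Le Cam [8, Ch. II].

**Theorem 1.** *For every $k$ and $K$:*

*(a) For every $\theta\in K^\circ$, $\sqrt n(\hat\theta_n-\theta)$ is bounded in probability.*

*(b) There are sets $K_n\subset K^\circ$ with $\mathrm{Leb}(K^\circ\setminus K_n)\to0$ such that (P1)–(P4) hold uniformly over $\theta\in K_n$ as $n\to\infty$.*

In (b), each convergence is measured in the bounded-Lipschitz metric.

The exceptions can be located. For $\theta=(\pi,B)$ put $\iota_n(t)=\operatorname{tr}I_n(\pi,tB)$. This function is nondecreasing, because deleting edges at random lowers $t$ and scaling $B$ is a translation in our coordinates. It is locally bounded, uniformly in $n$, by the information with known labels. Call $\theta$ **regular** along a sequence of sizes $n$ if, along that sequence,
$$\lim_{\varepsilon\downarrow0}\ \limsup_n\ \big[\iota_n(1+\varepsilon)-\iota_n(1-\varepsilon)\big]=0 .$$

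**Theorem 2.** *If $\theta\in K^\circ$ is regular along a sequence of sizes, then along it the eigenvalues of $I_n$ are eventually bounded away from $0$ and $\infty$, and (P1)–(P4) hold. On any ray $\{(\pi,tB):t>0\}$, every sequence of sizes has a subsequence along which all but countably many points are regular.*

The sparse binary **latent block model** has $\lfloor\gamma n\rfloor$ rows and $n-\lfloor\gamma n\rfloor$ columns, with $0<\gamma<1$ fixed. Row and column labels have laws $\pi$ and $\pi'$. Entries of block $(a,b)$ are Bernoulli$(B_{ab}/n)$, where $B$ is a positive rectangular matrix.

**Theorem 3.** *Theorems 1 and 2 hold for this model, with the ordering conditions imposed separately on the entries of $B\pi'$ and of $B^T\pi$.*

**Scope.** I do not prove that $I_n$ converges, or that a specified parameter is regular. By (P3), confidence regions do not require a limit of $I_n$. Tied degrees cannot be allowed in general, by the impossibility result of [12]. Nothing is claimed about computing the MLE or about its variational approximation.

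### 1.4 Idea of the proof

Expand the score in an orthogonal decomposition indexed by subgraphs, in the style of Hoeffding and Janson [9]. Let $\mathcal X$ multiply each term by the Euler characteristic of its subgraph. The score with known labels is an eigenfunction of $\mathcal X$ with eigenvalue $1$.

The main step shows that $\mathcal X$ almost preserves the functions of the unlabelled graph. Hence the observed score is also an approximate eigenfunction with eigenvalue $1$. Large subgraphs and cycles contribute nothing, and a forest of Euler characteristic $1$ is a tree. Sums over small trees are asymptotically Gaussian.

The cancellation in the main step is analogous to stationarity of the Bethe free energy. Using monotonicity to obtain regularity at most parameters is familiar from pinning arguments [5]. The likelihood tail bound follows the method of Ibragimov and Has'minskii [8]. The general question of when local asymptotic normality survives a loss of information goes back to Le Cam and Yang [10].

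## 2. Preliminaries

Put $p=B/n$, and write $p_e=p_{\sigma_u\sigma_v}$ for a pair $e=uv$. Extend the model to $2n$ vertices, keeping the same matrix $p$. Let $G_m$ be the graph induced on $[m]$. Throughout, $n$ is large and $n/2\le m\le m'\le2n$.

Let $\mathcal L_m$ be the $L^2$ space of functions of $(G_m,\sigma_{[m]})$, with norm $\|\cdot\|$. Let $\mathcal O_m\subset\mathcal L_m$ consist of the functions of $G_m$ alone. Constants are uniform on compact sets of parameters with distinct degrees. In (2.2) and Lemma 1 they are uniform on all compact subsets of $\Theta$.

The normalized score with known labels is
$$T_m=n^{-1/2}\Big(\sum_{v\le m}\nabla\log\pi_{\sigma_v}+\sum_{e\subset[m]}\frac{A_e-p_e}{1-p_e}\nabla\log p_e\Big).\tag{2.1}$$
It is a martingale in $m$. Let $S_m=n^{-1/2}\nabla\log P_\theta(G_m)$. Bernstein's inequality and Fisher's identity give
$$\|T_m\|_q\le C_q\ \ (q<\infty),\qquad S_m=\mathbb E[T_{m'}\mid G_m].\tag{2.2}$$
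In particular, $\|S_{m'}-S_m\|^2=\|S_{m'}\|^2-\|S_m\|^2$. For a function $\phi$ of the labels and of $\theta$,
$$\nabla\mathbb E[\phi\mid G_m]=\mathbb E[\nabla\phi\mid G_m]+\sqrt n\operatorname{Cov}(T_m,\phi\mid G_m).\tag{2.3}$$

Let $f_j(\lambda)=e^{-\lambda}\lambda^j/j!$. Let $m\nu_{a,j}$ be the number of vertices of $G_m$ with label $a$ and degree $j$. Let $n\nu'_{ij}$ be the number of ordered adjacent pairs in $G_n$ with degrees $i+1$ and $j+1$.

**Lemma 1.** *For fixed $i,j,q$, the differences*
$$\nu_{a,j}-\pi_af_j(d_am/n),\qquad \nu'_{ij}-\sum_{a,b}\pi_a\pi_bB_{ab}f_i(d_a)f_j(d_b)$$
*are $O(n^{-1/2})$ in $L^q$.*

*Proof.* Changing one edge changes either count by a bounded amount. Given the labels, the edge-exposure martingale therefore has bounded increments and predictable variance $O(n)$. Its $L^q$ norm is $O(\sqrt n)$ by the martingale Bernstein inequality.

By Poisson approximation, the conditional means of $\nu_{a,j}$ and $\nu'_{ij}$ equal the stated expressions up to $O(1/n)$, with $\pi$ replaced everywhere by the empirical label distribution. That distribution is within $O(n^{-1/2})$ of $\pi$ in $L^q$. ∎

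If $\lambda_1,\dots,\lambda_k$ are distinct and positive, the matrix $(f_j(\lambda_a))_{0\le j<k,\,a\le k}$ is a rescaled Vandermonde matrix. So there is a **decoder** $\psi:\mathbb N\to\mathbb R^k$, vanishing for $j\ge k$, with
$$\sum_j\psi(j)f_j(\lambda_a)=\mathbf e_a\qquad(a\in[k]),\tag{2.4}$$
where $\mathbf e_a$ is the $a$-th basis vector.

**Noisy labels.** Suppose $m'-m\ge\varepsilon n$, and take the decoder for $\lambda_a=d_a(m'-m)/n$. For $u\le m$ set
$$x_u=\psi\big(\text{number of neighbours of $u$ in }(m,m']\big),\qquad \xi_u=x_u-\mathbf e_{\sigma_u}.$$
Each $x_u$ is a function of $G_{m'}$.

Let $\mathcal F$ be generated by $G_m$ and $\sigma_{[m']}$. Given $\mathcal F$, the $\xi_u$ are independent and bounded by $C_\varepsilon$. Poisson approximation gives
$$|\mathbb E[\xi_u\mid\mathcal F]|\le\delta:=C_\varepsilon\big(|\tilde\pi-\pi|+1/n\big),$$
where $\tilde\pi$ is the empirical label distribution on $(m,m']$. The variable $\delta$ is bounded and independent of $(G_m,\sigma_{[m]})$, and $\mathbb E\delta^4\le C_\varepsilon n^{-2}$.

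**Lemma 2.** *For each $j$-subset $U\subset[m]$, let $Y_U$ be a multilinear form in $(\xi_u)_{u\in U}$ with $\mathcal F$-measurable coefficients and norm at most $c_U$. Then*
$$\mathbb E\Big[\Big(\sum_UY_U\Big)^2\,\Big|\,\mathcal F\Big]\le C_\varepsilon^j\sum_{i=0}^j\frac{(n\delta^2)^i}{i!}\sum_Uc_U^2 .$$

*Proof.* If $|U'\setminus U|=i$, then $2i$ of the vectors $\xi_u$ occur linearly in $Y_UY_{U'}$. Integrating them first gives $|\mathbb E[Y_UY_{U'}\mid\mathcal F]|\le c_Uc_{U'}C_\varepsilon^j\delta^{2i}$. For each $U$ there are at most $2^jm^i/i!$ such sets $U'$. Now use $2c_Uc_{U'}\le c_U^2+c_{U'}^2$. ∎

## 3. The Euler operator almost preserves observability

On $\mathcal L_m$, let $\mathbb E_v$ be conditional expectation given everything except $\sigma_v$ and the edge indicators at $v$. Let $\mathbb E_e$ be conditional expectation given everything except $A_e$. With $\Delta_eF=F|_{A_e=1}-F|_{A_e=0}$, we have
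$$(1-\mathbb E_e)F=(A_e-p_e)\Delta_eF,\qquad \|\Delta_eF\|^2\le Cn\|(1-\mathbb E_e)F\|^2.\tag{3.1}$$

Let $H$ be a graph on a subset of $[m]$, with isolated vertices allowed. Write $|H|$ for its number of vertices, $\ell(H)$ for its number of edges, and $\chi(H)=|H|-\ell(H)$. Let $\mathcal H_H$ consist of the functions
$$\phi(\sigma_{V(H)})\prod_{e\in H}(A_e-p_e),$$
where $\phi$ has mean zero in the label of each isolated vertex of $H$.

These spaces span $\mathcal L_m$: expand first in the edges given the labels, and then in the remaining labels. The projection $\mathbb E_v$ kills $\mathcal H_H$ if $v\in H$ and fixes it otherwise. The same holds for $\mathbb E_e$. Hence the spaces are orthogonal, and we write $F=\sum_HF_H$. The operators
$$\mathcal N=\sum_v(1-\mathbb E_v),\qquad \mathcal X=\sum_v(1-\mathbb E_v)-\sum_e(1-\mathbb E_e)$$
multiply $F_H$ by $|H|$ and by $\chi(H)$ respectively. They are compatible with the inclusions $\mathcal L_m\subset\mathcal L_{m'}$. By (2.1),
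$$\mathcal XT_m=T_m.\tag{3.2}$$

**Proposition 3.** *If $F\in\mathcal O_m$ and $m'-m\ge\varepsilon n$, then*
$$\operatorname{dist}(\mathcal XF,\mathcal O_{m'})\le C_\varepsilon n^{-1/2}\|\mathcal N^{3/2}F\| .$$

*Proof.* Let $G^{v,U}$ be $G_m$ with the neighbourhood of $v$ replaced by $U$. For $x\in(\mathbb R^k)^m$ define
$$\Psi_v(x)=\sum_a\pi_a\sum_{U\subset[m]\setminus v}F(G^{v,U})\prod_{u\in U}(px_u)_a\prod_{u\notin U\cup\{v\}}\big(1-(px_u)_a\big),$$
$$\Phi(x)=\sum_v\Psi_v(x)-\sum_{u<v}(x_u^Tp\,x_v)\,\Delta_{uv}F .$$
The coefficients of the polynomial $\Phi$ are functions of $G_m$.

At $x^\circ=(\mathbf e_{\sigma_u})_u$ we have $\Psi_v(x^\circ)=\mathbb E_vF$. Therefore
$$\mathcal XF=mF-\sum_eA_e\Delta_eF-\Phi(x^\circ).$$
Replacing $x^\circ$ by the noisy labels $x^\circ+\xi$ gives an element of $\mathcal O_{m'}$. It remains to bound $\Phi(x^\circ+\xi)-\Phi(x^\circ)$.

Since $\Psi_v$ is affine in each $x_u$,
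$$\Psi_v(x^\circ+\xi)=\sum_{U\subset[m]\setminus v}\sum_a\pi_a\,b_{v,a,U}\prod_{u\in U}(p\xi_u)_a,\qquad b_{v,a,U}=\mathbb E_v\Big[\Big(\prod_{u\in U}\Delta_{uv}\Big)F\,\Big|\,\sigma_v=a\Big].$$

*Linear terms.* Here the vertex and edge contributions nearly cancel. Put $z_{uv}=p\,\mathbf e_{\sigma_v}\Delta_{uv}F\in\mathbb R^k$. The part of $\Phi(x^\circ+\xi)$ that is linear in $\xi$ is $\sum_u\xi_u^Tg_u$, where
$$g_u=-\sum_{v\ne u}(1-\mathbb E_v)z_{uv}.$$
At most $|H|$ values of $v$ contribute to $(g_u)_H$. By Cauchy–Schwarz,
$$\|g_u\|^2\le\sum_{v\ne u}\sum_H|H|\,\|(z_{uv})_H\|^2=\sum_{v\ne u}\sum_w\|(1-\mathbb E_w)z_{uv}\|^2 .$$

For $w\notin\{u,v\}$, the operator $\mathbb E_w$ commutes with $\Delta_{uv}$ and with multiplication by functions of $\sigma_v$. By (3.1), the corresponding term is at most $Cn^{-1}\|(1-\mathbb E_{uv})(1-\mathbb E_w)F\|^2$. For $w\in\{u,v\}$, it is at most $\|z_{uv}\|^2\le Cn^{-1}\|(1-\mathbb E_{uv})F\|^2$. Summing,
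$$\sum_u\|g_u\|^2\le\frac Cn\sum_H\ell(H)|H|\,\|F_H\|^2\le\frac Cn\|\mathcal N^{3/2}F\|^2 .$$
Lemma 2 with $j=1$ now gives the required bound, because $\delta$ is independent of the $g_u$ and $\mathbb E[n\delta^2]\le C_\varepsilon$.

*The quadratic edge term.* Apply Lemma 2 with $j=2$ and $c_{uv}=C|\Delta_{uv}F|/n$. By (3.1),
$$\Big\|\sum_{u<v}(\xi_u^Tp\,\xi_v)\Delta_{uv}F\Big\|^2\le\frac{C_\varepsilon}{n^2}\sum_e\|\Delta_eF\|^2\le\frac{C_\varepsilon}n\sum_H\ell(H)\|F_H\|^2 .$$

*Higher vertex terms.* Let $Q_v$ be the part of $\Psi_v(x^\circ+\xi)$ with $|U|\ge2$, and let $V_v=\mathbb E_v(F-\mathbb E_vF)^2$. Bessel's inequality in the edges at $v$, given $\sigma_v$, shows that for $j\ge1$,
$$(c/n)^j\sum_a\pi_a\sum_{|U|=j}b_{v,a,U}^2\le V_v .$$
So the terms of degree $j$ have $\sum_Uc_U^2\le(C/n)^jV_v$. Apply Lemma 2, write $j=i+l$, and use that $\delta$ is bounded:
$$\mathbb E[Q_v^2\mid\mathcal F]^{1/2}\le V_v^{1/2}\sum_{i+l\ge2}\Big(\frac{C_\varepsilon}{\sqrt n}\Big)^l\frac{(C_\varepsilon\delta)^i}{\sqrt{i!}}\le C_\varepsilon\big(n^{-1}+\delta^2\big)V_v^{1/2}.$$
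Thus $\|Q_v\|\le C_\varepsilon n^{-1}\|(1-\mathbb E_v)F\|$, and $\|\sum_vQ_v\|\le C_\varepsilon n^{-1/2}\|\mathcal N^{1/2}F\|$. ∎

To iterate this estimate we need smoothing. Let $R_m$ average over all permutations of the vertices in $[m]$. It is an orthogonal projection on $\mathcal L_m$, commutes with $\mathcal X$ and $\mathcal N$, and preserves $\mathcal O_m$. Also $R_{m'}R_m=R_{m'}$.

If $m'-m\ge\varepsilon n$, there is $\rho=\rho(\varepsilon)<1$ such that, for all $f\in\mathcal L_m$ and all weights $\omega(H)\ge0$ depending only on the isomorphism type of $H$,
$$\sum_H\omega(H)\|(R_{m'}f)_H\|^2\le\sum_H\omega(H)\rho^{2|H|}\|f_H\|^2.\tag{3.3}$$
To prove this, we may assume $f=R_mf$. The components in one isomorphism class are then permuted copies of one another. Applying $R_{m'}$ multiplies each by $\beta=\binom m{|H|}/\binom{m'}{|H|}$ and multiplies their number by $1/\beta$. Their total squared norm is thus multiplied by $\beta\le(m/m')^{|H|}$.

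Since $|\chi(H)|\le|H|^2$, (3.3) shows that $\mathcal N^jR_{m'}$ and $\mathcal X^jR_{m'}$ have norm at most $C_{j,\varepsilon}$ on $\mathcal L_m$.

**Corollary 4.** *If $f\in\mathcal O_m$ and $m'-m\ge\varepsilon n$, then for every $j\ge0$,*
$$\operatorname{dist}(\mathcal X^jR_{m'}f,\mathcal O_{m'})\le C_{j,\varepsilon}n^{-1/2}\|f\| .$$

*Proof.* The case $j=0$ is clear. Take $m<m_1<m_2<m'$ with gaps at least $\varepsilon n/4$, and assume $\|f\|=1$. By induction, $\mathcal X^{j-1}R_{m_1}f=g+g'$ with $g\in\mathcal O_{m_1}$, $g'\in\mathcal L_{m_1}$, $\|g\|=O(1)$ and $\|g'\|=O(n^{-1/2})$. Then
$$\mathcal X^jR_{m'}f=R_{m'}\mathcal X(R_{m_2}g)+\mathcal XR_{m'}g' .$$
Apply Proposition 3 to $R_{m_2}g$. The bounds following (3.3) control $\|\mathcal N^{3/2}R_{m_2}g\|$ and the last term. ∎

## 4. The score is a sum over small trees

In the proofs of this section, $S$ and $T$ denote one coordinate of the scores.

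**Lemma 5.** *Let $\Gamma$ be a fixed nonempty graph without isolated vertices, and let $m'-m\ge\varepsilon n$. As $n\to\infty$ with $\varepsilon$ fixed,*
$$\sum_{H\text{ containing a copy of }\Gamma}\|(S_m)_H\|^2\le C_\Gamma\,n^{\chi(\Gamma)}\big(\|S_{m'}-S_m\|+o(1)\big)^2,$$
*where $C_\Gamma$ does not depend on $\varepsilon$.*

*Proof.* Place $\Gamma$ on $[r]$ and put $\Delta_\Gamma=\prod_{e\in\Gamma}\Delta_e$. By symmetry and (3.1), the left side is at most
$$m^r\Big\|\prod_{e\in\Gamma}(1-\mathbb E_e)S_m\Big\|^2\le C_\Gamma n^{\chi(\Gamma)}\|\Delta_\Gamma S_m\|^2 .$$
The function $\Delta_\Gamma S_m$ does not depend on the edge indicators of $\Gamma$. At the cost of a factor $2$, we may restrict to the event that they all vanish. There, $\Delta_\Gamma S_m$ is a signed sum of the differences $S_m(G+E)-S_m(G)$ over sets $E$ of edges of $\Gamma$.

Let $\phi=\prod_{e\in E}np_e/(1-p_e)$. This function of $\sigma_{[r]}$ is bounded above and below and has bounded gradient in $\theta$. Since $P_\theta(G+E)/P_\theta(G)=n^{-|E|}\mathbb E[\phi\mid G]$, (2.3) gives
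$$|S_m(G+E)-S_m(G)|\le C_\Gamma\big(|\operatorname{Cov}(T_m,\phi\mid G)|+n^{-1/2}\big).$$
It remains to bound $\alpha=\|\operatorname{Cov}(T_m,\phi\mid G_m)\|$, which is $O(1)$.

Take $L=\lfloor m/r\rfloor$ disjoint ordered $r$-tuples $U_i$. Put $c_i=\operatorname{Cov}(T_m,\phi(\sigma_{U_i})\mid G_m)$, so that $\|c_i\|=\alpha$. Extend $\phi$ multilinearly to $(\mathbb R^k)^r$ and set
$$W=\frac1L\sum_ic_i\phi(\sigma_{U_i}),\qquad W'=\frac1L\sum_ic_i\phi(x_{U_i})\in\mathcal O_{m'} .$$
Given $\mathcal F$, the variables $\phi(x_{U_i})$ are independent and bounded, with means $\phi(\sigma_{U_i})+O(\delta)$. Hence $\|W-W'\|\to0$. Also $\|W\|\le C_\Gamma\alpha$.

Since $T_{m'}-T_m\perp\mathcal L_m$ and $T_{m'}-S_{m'}\perp\mathcal O_{m'}$,
$$\alpha^2=\langle T_{m'}-S_m,W\rangle=\langle S_{m'}-S_m,W\rangle+o(1)\le C_\Gamma\alpha\|S_{m'}-S_m\|+o(1).$$
So $\alpha\le C_\Gamma\|S_{m'}-S_m\|+o(1)$. ∎

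Fix a sequence of sizes and parameters $\theta_n\to\theta\in K^\circ$. Call $s\in(1/2,2)$ a **continuity point** if, under $P_{\theta_n}$,
$$\eta(\varepsilon):=\limsup_n\|S_{\lfloor sn\rfloor}-S_{\lfloor(s-\varepsilon)n\rfloor}\|\longrightarrow0\qquad(\varepsilon\downarrow0).$$

A **tree statistic** is a sum $n^{-1/2}\sum_HY_H$ over trees $H$ with at most $r$ vertices. Here $Y_H$ depends only on the labels and edge indicators of $H$, and
$$|Y_H|\le C\prod_{e\in H}(A_e+1/n),$$
with $r$ and $C$ independent of $n$. Single vertices count as trees, so $T_m$ is a tree statistic.

**Proposition 6.** *Let $s$ be a continuity point and $N=\lfloor sn\rfloor$. For every $\tau>0$ there is a tree statistic $Y$ with $\limsup_n\|S_N-Y\|\le\tau$.*

*Proof.* Put $m=\lfloor(s-\varepsilon)n\rfloor$ and $F=R_NS_m$. Since $R_NS_N=S_N$, we have $\limsup_n\|S_N-F\|\le\eta(\varepsilon)$.

*Step 1: large subgraphs.* By (3.3), the part of $F$ with $|H|>r$ has norm at most $C\rho^r$. Let $n\to\infty$, then $r\to\infty$, then $\varepsilon\to0$. This gives
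$$\lim_{r\to\infty}\limsup_n\sum_{|H|>r}\|(S_N)_H\|^2=0 .$$

*Step 2: cycles.* Fix $r$ and apply Lemma 5 to the cycles of length at most $r$. The part of $S_N$ on graphs with $|H|\le r$ that contain a cycle has norm at most $C_r\eta(\varepsilon)+o(1)$. As $\varepsilon$ is arbitrary, this norm tends to zero.

*Step 3: Euler characteristic.* Let $\Pi$ project onto the graphs with $\chi(H)=1$. Fix $\varepsilon$ and $\zeta>0$. There is a polynomial $Q$ with
$$\sup_{j\in\mathbb N}\rho^j\,|Q(j)-\mathbf 1_{j=1}|\le\zeta .$$
Indeed, suppose $a\in\ell^1$ annihilates all sequences $(\rho^jQ(j))_j$. Then $\sum_ja_j\rho^jz^j$ is analytic for $|z|<1/\rho$ and vanishes to infinite order at $z=1$, so $a=0$. By Hahn–Banach these sequences are dense in $c_0$.

By (3.3),
$$\|(Q(\mathcal X)-\Pi)F\|^2\le\sum_H|Q(\chi(H))-\mathbf 1_{\chi(H)=1}|^2\rho^{2|H|}\|(S_m)_H\|^2 .$$
Split this sum into three parts.

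- Terms with $\chi(H)\ge0$ contribute at most $C\zeta^2$, because $\chi(H)\le|H|$.
- Terms with $\chi(H)<0$ and $|H|\le r$ contribute $O(1/n)$. This is Lemma 5 applied to $H$ with its isolated vertices removed.
- The remaining terms tend to zero as $r\to\infty$, uniformly in $n$, because $|\chi(H)|\le|H|^2$.

Corollary 4 gives $\operatorname{dist}(Q(\mathcal X)F,\mathcal O_N)\to0$. Letting $\zeta\to0$ and then $\varepsilon\to0$, we obtain $\operatorname{dist}(\Pi S_N,\mathcal O_N)\to0$.

Now $\Pi T_N=T_N$ by (3.2), and $T_N-S_N\perp\mathcal O_N$. Therefore
$$\|S_N\|^2=\langle T_N,S_N\rangle=\langle T_N,\Pi S_N\rangle=\langle S_N,\Pi S_N\rangle+o(1)=\|\Pi S_N\|^2+o(1).$$
So $\|S_N-\Pi S_N\|\to0$.

*Conclusion.* A forest with $\chi=1$ is a tree. Hence $S_N$ is approximated by the sum of its components on trees with at most $r$ vertices, for $r$ large.

Write such a component as $n^{-1/2}\phi_H\prod_{e\in H}(A_e-p_e)$. By symmetry its squared norm is at most $C_rn^{-|H|}$. By direct computation it is at least $c_rn^{-1-\ell(H)}\max\phi_H^2$. Since $|H|=\ell(H)+1$, the $\phi_H$ are bounded. So the sum is a tree statistic. ∎

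## 5. Adding vertices is worth no more than adding edges

Proposition 6 needs continuity in the number of vertices, whereas regularity concerns the edge density. The next lemma connects them. Let $\iota(m,t)=\|S_m\|^2$ at the parameter $(\pi,tB)$, so that $\iota(n,t)=\iota_n(t)$.

**Lemma 7.** *For $t\in[1/2,2]$ and $n/2\le m<2n$,*
$$\iota(m+1,t)\le\iota(m,t+C/n)+C/n .$$

*Proof.* Write $*$ for vertex $m+1$. Give each pair $e$ the edge probability $t_ep_e$, where $t_e=t$ inside $[m]$ and $t_e=t_*$ for pairs containing $*$. Let $\mathcal D$ consist of this graph and the label $\sigma_*$. Let $n\mathcal I(t,t_*)$ be the trace of its Fisher information about $\theta$, and let $T$ be the normalized score with all labels known. The moment bound in (2.2) and the identity (2.3) remain valid.

The function $\mathcal I$ is continuous at $t_*=0$, since each outcome has probability equal to a power of $t_*$ times a smooth positive function. Also
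$$\iota(m+1,t)\le\mathcal I(t,t),\qquad \mathcal I(t,0)\le\iota(m,t)+C/n .$$
It suffices to prove
$$\partial_{t_*}\mathcal I\le\frac{C_0}n\,(1+\partial_t\mathcal I)\qquad(1/2\le t\le3,\ 0<t_*\le2).\tag{5.1}$$
Indeed, $y\mapsto\mathcal I(t+C_0(t-y)/n,\,y)$ then has derivative at most $C_0/n$ on $(0,t)$. Integrating, and using that $\iota(m,\cdot)$ is nondecreasing, proves the lemma.

*The value of one pair.* Let $\bar p$ be the conditional mean of $p_e$ given all of $\mathcal D$ except $A_e$. By the chain rule for Fisher information,
$$n\mathcal I=(\text{a term free of }t_e)+\mathbb E\frac{t_e|\nabla\bar p|^2}{\bar p(1-t_e\bar p)} .$$
Hence $n^2\partial_{t_e}\mathcal I\asymp\mathbb E|n\nabla\bar p|^2\asymp\mathbb E[\mathbf 1_{A_e=0}|n\nabla\bar p|^2]$.

Put $\kappa_{uv}=\sqrt n\operatorname{Cov}(T,B_{\sigma_u\sigma_v}\mid\mathcal D)$. On $\{A_e=0\}$,
$$\frac{n\bar p}{1-t_e\bar p}=\mathbb E\Big[\frac{np_e}{1-t_ep_e}\,\Big|\,\mathcal D\Big].$$
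By (2.3), on this event $n\nabla\bar p/(1-t_e\bar p)^2$ differs from $\kappa_e$ by a term bounded in $L^2$. On the complement, $\mathbb E[A_e|\kappa_e|^2]\le Cn\,\mathbb E[A_e|T|^2]\le C$, because $A_e$ changes $T$ by only $O(n^{-1/2})$. Thus
$$1+n^2\partial_{t_e}\mathcal I\asymp1+\|\kappa_e\|^2.\tag{5.2}$$

*Imitating the new vertex.* Take the decoder (2.4) for $\lambda_a=td_am/n$. For $v\le m$ put
$$y_v=\frac{\psi_{\sigma_*}(\deg_{G_m}v)}{m\,\pi_{\sigma_*}} .$$
These weights are functions of $\mathcal D$ and are $O(1/n)$. By Lemma 1 and (2.4), for each $u\le m$,
$$\Big\|\sum_{v\le m,\ v\ne u}y_vB_{\sigma_u\sigma_v}-B_{\sigma_u\sigma_*}\Big\|_4\le Cn^{-1/2}.$$
Since $\|T\|_4\le C$, it follows that $\|\kappa_{u*}-\sum_vy_v\kappa_{uv}\|\le C$. Therefore
$$\|\kappa_{u*}\|^2\le C+\frac Cn\sum_{v\le m,\ v\ne u}\|\kappa_{uv}\|^2 .$$
Sum over $u$ and apply (5.2) to both sides. This gives (5.1). ∎

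Iterating Lemma 7 gives, for small $\varepsilon$ and large $n$,
$$\iota(\lfloor(1+\varepsilon)n\rfloor,1)-\iota(\lfloor(1-\varepsilon)n\rfloor,1)\le\iota_n(1+C\varepsilon)-\iota_n(1-C\varepsilon)+C\varepsilon.\tag{5.3}$$

## 6. The local expansion

Fix $\theta\in K^\circ$. Write $P_h,\mathbb E_h,T^h,S^h$ for the objects at the parameter $\theta+h/\sqrt n$.

**Lemma 8.** *Fix $h$. Let $s$ be a continuity point for both $\theta$ and $\theta+h/\sqrt n$, let $N=\lfloor sn\rfloor$, and suppose $\operatorname{Cov}_0(S_N^0)\to I$. Then:*

- *$S_N^0\Rightarrow N(0,I)$ under $P_0$;*
- *$S_N^h-S_N^0+Ih\to0$ in probability under both $P_0$ and $P_h$;*
- *$\mathbb E_h|S_N^h|^2\to\operatorname{tr}I$.*

*Proof.* We first show that the $j$-th cumulant of a tree statistic under $P_0$ is $O(n^{1-j/2})$. The joint cumulant of $Y_{H_1},\dots,Y_{H_j}$ vanishes unless $H=\bigcup H_i$ is connected. In that case the moment–cumulant formula bounds it by $Cn^{-\ell(H)}$. There are $O(n^{|H|})$ tuples whose union has a given type, and $|H|\le\ell(H)+1$. This proves the bound. So centred tree statistics have bounded variances and only Gaussian joint limits.

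Drop the subscript $N$. With the labels known, Taylor expansion and the law of large numbers give
$$\log\frac{P_h(G_N,\sigma_{[N]})}{P_0(G_N,\sigma_{[N]})}=h^TT^0-\tfrac12h^TJh+o_P(1),\qquad T^h=T^0-Jh+o_P(1),$$
where $J=\lim\operatorname{Cov}_0(T^0)$ and $T^0\Rightarrow N(0,J)$. By Le Cam's first lemma [13, Ch. 6], $P_0$ and $P_h$ are mutually contiguous.

Thus $(T^0,S^0,S^h)$ is tight under $P_0$. Let $(T,S,S')$ be a subsequential limit in law. By Proposition 6 and contiguity, the vector is approximated arbitrarily well in $P_0$-probability by tree statistics. Their means are bounded, by tightness and the variance bound. So the law of $(T,S,S')$ is a weak limit of Gaussian laws, hence Gaussian.

Both $S^0$ and $S^h$ are functions of the graph. So for bounded continuous $g$,
$$\mathbb E_0[(T^0-S^0)g(S^0,S^h)]=0,\qquad \mathbb E_h[(T^h-S^h)g(S^0,S^h)]=0 .$$
Pass to the limit using (2.2) and Le Cam's third lemma. If $\mathbb E'$ denotes the limit law tilted by $e^{h^TT-h^TJh/2}$, we obtain
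$$\mathbb E[T\mid S,S']=S,\qquad \mathbb E'[T-Jh\mid S,S']=S' .$$

By the first identity and Gaussianity, $T-S$ is independent of $(S,S')$ and has law $N(0,J-I)$. After tilting it remains independent of $(S,S')$ and has mean $(J-I)h$. The second identity then reads $S'=S-Ih$.

Finally, $S\sim N(0,I)$ before tilting and $S\sim N(Ih,I)$ after it. So $S'\sim N(0,I)$ after tilting, and uniform integrability gives the last claim. ∎

Now suppose that $\theta$ is regular along a sequence on which $I_n\to I$. We show that the conclusions of Lemma 8 hold at $s=1$, for every $h$.

Fix $h$. By Helly's theorem, any subsequence has a further one along which the monotone functions $s\mapsto\mathbb E_0|S^0_{\lfloor sn\rfloor}|^2$ and $s\mapsto\mathbb E_h|S^h_{\lfloor sn\rfloor}|^2$ converge pointwise. Call the limits $g_0$ and $g_h$.

By Lemma 8, applied along a further subsequence where the covariance converges, $g_h(s)=g_0(s)$ wherever both are continuous. These points are dense. By (5.3), $g_0$ is continuous at $1$. By monotonicity, so is $g_h$. Lemma 8 therefore applies at $s=1$. Since the subsequence was arbitrary,
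$$S_n^0\Rightarrow N(0,I)\ \text{ under }P_0,\qquad S_n^h-S_n^0+Ih\to0\ \text{ in $P_h$-probability}.\tag{6.1}$$

Let $Z_n(h)=P_h(G_n)/P_0(G_n)$. For $y\in[0,1]$ put
$$W(y)=Z_n(yh)\exp\big(-yh^TS_n^0+\tfrac12y^2h^TIh\big).$$
Then $W(0)=1$ and $W'(y)=W(y)\,h^T(S_n^{yh}-S_n^0+yIh)$. For every $M$,
$$\mathbb E_0\big[\mathbf 1_{|S_n^0|\le M}|W(1)-1|\big]\le C_{M,h}\int_0^1\mathbb E_{yh}\big[\mathbf 1_{|S_n^0|\le M}|S_n^{yh}-S_n^0+yIh|\big]\,dy .$$
The variable inside the last expectation is bounded in $L^2(P_{yh})$ and tends to zero in probability by (6.1). By dominated convergence the right side tends to zero. Hence, for every fixed $h$,
$$Z_n(h)-\exp\big(h^TS_n^0-\tfrac12h^TIh\big)\to0\quad\text{in $P_0$-probability}.\tag{6.2}$$

## 7. Proofs of Theorems 1 and 2

### Likelihood tails and Theorem 1(a)

This part holds for every $\theta\in K^\circ$, regular or not.

For a multi-index $\alpha$, the ratio $\partial_h^\alpha P_h(G_n,\sigma)/P_h(G_n,\sigma)$ is a polynomial in $T_n^h$ and in the higher $h$-derivatives of $\log P_h(G_n,\sigma)$. Those higher derivatives are bounded. For any event $\mathcal A$ determined by $G_n$, Cauchy–Schwarz therefore gives
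$$\mathbb E_0\big[\mathbf 1_{\mathcal A}|\partial^\alpha Z_n(h)|\big]\le\sum_{G\in\mathcal A,\ \sigma}|\partial_h^\alpha P_h(G,\sigma)|\le C_\alpha P_h(\mathcal A)^{1/2}.\tag{7.1}$$
This is uniform while $\theta+h/\sqrt n$ stays in a compact subset of $\Theta$. We also use Sobolev's inequality on a unit cube $Q$:
$$\sup_Q|f|\le C\sum_{|\alpha|\le D}\int_Q|\partial^\alpha f|.\tag{7.2}$$

Let $Y$ list the frequencies of the degrees $0,\dots,2k-1$ in $G_n$, together with the $\nu'_{ij}$ for $0\le i,j<k$. Let $\mu(\theta)$ be its limit, given by Lemma 1. We claim that
$$|\mu(\theta')-\mu(\theta)|\ge c|\theta'-\theta|\qquad(\theta'\in K).\tag{7.3}$$

The degree frequencies give the moments of orders $0,\dots,2k-1$ of the measure with mass $\pi_ae^{-d_a}$ at $d_a$. These moments determine a measure with at most $k$ atoms. So they determine $d$ and $\pi$. The limits of the $\nu'_{ij}$ then determine $B$, since $(f_j(d_a))$ is invertible.

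The differential of $\mu$ at $\theta$ is injective by the same two steps, because the Jacobian of the moments in the masses and atoms is a nonsingular confluent Vandermonde matrix. Compactness gives (7.3).

Let $\mathcal A=\{|Y-\mu(\theta)|\le M/\sqrt n\}$. By Lemma 1, $P_0(\mathcal A^c)\le C/M^2$. Cover $\sqrt n(K-\theta)$ by the unit lattice cubes that meet it. By Lemma 1 and (7.3), on these cubes $P_h(\mathcal A)\le C|h|^{-2D-2}$ once $|h|$ exceeds a constant depending on $M$. Summing (7.1) and (7.2) over the cubes gives, for large $R$,
$$\mathbb E_0\Big[\mathbf 1_{\mathcal A}\Big(\sup_{|h|\ge R}Z_n(h)+\int_{|h|\ge R}Z_n(h)\,dh\Big)\Big]\le\frac CR,\tag{7.4}$$
where $h$ ranges over $\sqrt n(K-\theta)$.

The point $\hat h=\sqrt n(\hat\theta_n-\theta)$ satisfies $Z_n(\hat h)\ge1$. So $P_0(|\hat h|\ge R)\le C/M^2+C/R$, which proves Theorem 1(a).

### Theorem 2

Let $\theta$ be regular. Since $I_n$ is bounded, it suffices to work along subsequences on which $I_n\to I$.

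By (7.1) with $\mathcal A$ the whole space, and (7.2), the $C^3$ norm of $Z_n$ on each ball is bounded in probability. By Arzelà–Ascoli, (6.2) then holds in $C^2$ on each ball. The exponential in (6.2) is bounded below in probability there. Hence
$$\log Z_n(h)-h^TS_n+\tfrac12h^TIh\to0\quad\text{in probability, in $C^2$ on each ball}.\tag{7.5}$$

The matrix $I$ is nonsingular. Otherwise, for $h\ne0$ in its kernel, (7.5) would give $Z_n(Rh)\to1$ for every $R$. This contradicts (7.4).

Now (6.1) and (7.5) give (P1). The maximizer $\hat h$ is tight and the approximating quadratic is strictly concave. So $\hat h-I^{-1}S_n\to0$, which gives (P2).

Evaluating (7.5) and its Hessian at $\hat h$ gives (P3), since $2\log Z_n(\hat h)=S_n^TI^{-1}S_n+o_P(1)$.

The posterior density of $h$ is proportional to $Z_n(h)$ times the prior density at $\theta+h/\sqrt n$. Using (7.5) on balls and (7.4) outside them, the posterior approaches $N(I^{-1}S_n,I^{-1})$ in total variation. This gives (P4).

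Finally, fix a ray. By Helly's theorem, every sequence of sizes has a subsequence along which $\iota_n$ converges pointwise on $(0,\infty)$ to a monotone function. The parameter $(\pi,tB)$ is regular whenever the limit is continuous at $t$. This excludes only countably many $t$. ∎

### Theorem 1(b)

Statements (P1)–(P4) form a countable list of convergences in law, taking $R$ to be an integer and viewing convergence to zero as convergence to a point mass. Let $e_n(\theta)\in[0,1]$ be a weighted sum of the corresponding bounded-Lipschitz distances, with positive summable weights. Put $e_n(\theta)=1$ if $I_n(\theta)$ is singular.

In our coordinates, rays are parallel lines. Fix one. By Theorem 2, every subsequence has a further one along which $e_n\to0$ at almost every point of the line in $K^\circ$. By dominated convergence, the integral of $e_n$ over this part of the line tends to zero along the full sequence.

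Fubini's theorem and dominated convergence now give $b_n:=\int_{K^\circ}e_n\to0$. Take $K_n=\{\theta\in K^\circ:e_n(\theta)\le\sqrt{b_n}\}$. By Markov's inequality, $\mathrm{Leb}(K^\circ\setminus K_n)\le\sqrt{b_n}$. ∎

**Remark 9 (information is lost).** In contrast to [2, 3], $\liminf_n\|T_n-S_n\|>0$ for every $\theta$. To see this, put
$$q_v=\frac{\pi_1\prod_{u\ne v}(1-p_{1\sigma_u})}{\sum_a\pi_a\prod_{u\ne v}(1-p_{a\sigma_u})},\qquad g_v=\mathbf 1_{\deg v=0}(\mathbf 1_{\sigma_v=1}-q_v),\qquad U=n^{-1/2}\sum_{v\le n}g_v .$$
Each $g_v$ has mean zero given $G_n$ and the other labels, so $U\perp\mathcal O_n$. Changing another label changes $g_v$ by $O(1/n)$, so $\mathbb E[g_ug_v]=O(1/n)$ for $u\ne v$ and $\|U\|\le C$.

Differentiating $\mathbb E_\theta U=0$ in $\pi_1$ shows that the first coordinate of $\mathbb E[(T_n-S_n)U]$ equals $\mathbb E[\mathbf 1_{\deg v=0}\,\partial_{\pi_1}q_v]$. This is bounded below by a positive constant. So the efficient covariance in (P2) differs from the one with known labels.

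## 8. Proof of Theorem 3

View the matrix as a bipartite graph. Declare vertex $i$ a row if $\lfloor\gamma i\rfloor>\lfloor\gamma(i-1)\rfloor$, and a column otherwise. Every interval of $j$ vertices then contains $\gamma j+O(1)$ rows. The class degrees are $(1-\gamma)(B\pi')_a$ for rows and $\gamma(B^T\pi)_b$ for columns.

Read "pair" as "row–column pair" throughout. Require permutations and isomorphisms to preserve sides, and give each vertex the label set and label law of its side. Then (2.1)–(2.3), (3.1), (3.2) and the identity for $g_u$ in Proposition 3 are unchanged. The remaining changes are as follows.

1. Lemma 1 is applied on each side, and each side has its own decoder. The noisy label of $u$ counts its neighbours among the new vertices of the opposite side. The variable $\delta$ includes the empirical errors of both sides.
2. In (3.3), $\beta$ becomes a product of two binomial ratios, one for each side. It is still at most $\rho^{2|H|}$ for some $\rho(\varepsilon)<1$.
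3. In Lemma 5, take $L\ge c_\Gamma n$ disjoint tuples whose sides match those of $\Gamma$.
4. In Lemma 7, $v$ ranges over the side of $*$ and $u$ over the opposite side. In the denominator of $y_v$, replace $m$ by the number of vertices of $[m]$ on the side of $*$.
5. In (7.3), row-degree frequencies determine $\pi$ and the row-class degrees. Column-degree frequencies determine $\pi'$ and the column-class degrees. The edge frequencies then determine $B$ through the two invertible Poisson matrices.

Both sides have size proportional to $n$, so every estimate keeps its order. Sections 2–7 therefore prove Theorem 3. ∎

## References

1. P. Bickel, A. Chen, E. Levina. The method of moments and degree distributions for network models. *Ann. Statist.* 39 (2011), 2280–2301.
2. P. Bickel, D. Choi, X. Chang, H. Zhang. Asymptotic normality of maximum likelihood and its variational approximation for stochastic blockmodels. *Ann. Statist.* 41 (2013), 1922–1943.
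3. V. Brault, C. Keribin, M. Mariadassou. Consistency and asymptotic normality of latent block model estimators. arXiv:1704.06629.
4. A. Celisse, J.-J. Daudin, L. Pierre. Consistency of maximum-likelihood and variational estimators in the stochastic block model. arXiv:1105.3288.
5. A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborová. Information-theoretic thresholds from the cavity method. *Adv. Math.* 333 (2018).
6. A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E* 84 (2011), 066106.
7. S. Ghandali. Slow beats fast at the Kesten–Stigum threshold. arXiv:2610.08872.
8. I. Ibragimov, R. Has'minskii. *Statistical Estimation: Asymptotic Theory.* Springer, 1981.
9. S. Janson. Orthogonal decompositions and functional limit theorems for random graph statistics. *Mem. Amer. Math. Soc.* 111 (1994).
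10. L. Le Cam, G. Yang. On the preservation of local asymptotic normality under information loss. *Ann. Statist.* 16 (1988), 483–520.
11. M. Mariadassou, T. Tabouy. Consistency and asymptotic normality of stochastic block models estimators from sampled data. arXiv:1903.12488.
12. E. Mossel, J. Neeman, A. Sly. Reconstruction and estimation in the planted partition model. *Probab. Theory Related Fields* 162 (2015).
13. A. van der Vaart. *Asymptotic Statistics.* Cambridge University Press, 1998.
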